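\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\providecommand{\R}{\mathbb{R}}
\providecommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hc}{\mathcal H_\infty}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1. }}
\newcommand{\substep}[1]{\medskip\noindent\textit{Substep #1. }}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\title[Regularity for Hessian equations]{On the regularity of solutions to Hessian equations in the critical Sobolev class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much integrability of the second derivatives forces a solution of the $k$-Hessian equation in $\R^n$, $3\leq k\leq n$, to be classical. The answer is $W^{2,s}$ with $s\geq\frac{k(k-1)}2$. This condition is optimal, does not depend on $n$, and replaces the condition $s>\frac{k(n-1)}2$ of Urbas~[Calc.~Var.~'01]. For the complex Hessian equation in $\C^n$, $2\leq k\leq n$, we obtain the optimal condition $s\geq k(k-1)$.
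\end{abstract}

\maketitle

\section{Introduction and main results}

This note is concerned with interior regularity for the Hessian equation
\begin{equation}\label{eq:hess}
S_k(D^2u):=\sigma_k(\lambda(D^2u))=f\qquad\mbox{in $\Omega$},
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain and $\sigma_k$, $2\leq k\leq n$, is the $k$-th elementary symmetric polynomial in $n$ variables. We treat two settings at once. In the \emph{real case}, $N=n$ and $\lambda(D^2u)$ is the vector of eigenvalues of $D^2u$. In the \emph{complex case}, $\R^N=\C^n$ and $\lambda(D^2u)$ is the vector of eigenvalues of $(u_{z_i\bar z_j})$. The equation is elliptic on the cone of symmetric $N\times N$ matrices
$$\Gamma:=\{X\,:\,S_1(X)>0,\dots,S_k(X)>0\}.$$
On the right-hand side we impose
\begin{assumption}\label{ass}
The function $f$ belongs to $C^{1,1}(\overline\Omega)$ and $f\geq m$ for some constant $m>0$.
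\end{assumption}

Smooth data on a suitably convex domain give rise to smooth solutions \cite{CNS}. Local regularity, however, fails even for analytic $f$. This was shown by Pogorelov \cite{P78} and Urbas \cite{U90} in the real case with $k\geq3$, and by B\l ocki \cite{B99} in the complex case. It is thus natural to ask for which exponents $s$ a solution of class $W^{2,s}$ has to be regular. The classical results read as follows.
\begin{itemize}
\item[(A)] In the real case, $s>\frac{k(n-1)}2$ is sufficient. This is due to Urbas \cite{U01}, who had earlier obtained the condition $s>\frac{kn}2$ in \cite{U00}.
\item[(B)] In the complex case, $s>n(k-1)$ is sufficient. This is due to B\l ocki and Dinew \cite{BD11} for $k=n$ and to Dinew and Ko\l odziej \cite{DK14} for general $k$.
\end{itemize}
For Monge--Amp\`ere equations, that is $k=n$, these exponents match the counterexamples, and the real borderline case $s=\frac{n(n-1)}2$ is treated by Collins and Mooney \cite{CM17}. For $k<n$, the counterexamples only cover $s<\frac{k(k-1)}2$ and $s<k(k-1)$, respectively. This leaves a gap which grows linearly with $n$ and which, as far as we know, has remained open. Here we close it in both settings, including the borderline exponent. We work with the following notion of solution.

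\begin{definition}
A function $u\in C(\Omega)\cap W^{2,1}_{\rm loc}(\Omega)$ is an admissible solution of \eqref{eq:hess} if $D^2u\in\Gamma$ and $S_k(D^2u)=f$ almost everywhere in $\Omega$.
\end{definition}

Three numbers are fixed for the whole paper:
\begin{equation}\label{def:nu}
\nu:=\begin{cases}k-1&\mbox{in the real case,}\\ 2(k-1)&\mbox{in the complex case,}\end{cases}\qquad d:=N-\nu,\qquad p:=\frac{k\nu}2.
\end{equation}
Thus $p=\frac{k(k-1)}2$ in the real case and $p=k(k-1)$ in the complex case. Our main result is

\begin{theorem}\label{T:1}
Let $3\leq k\leq n$ in the real case and $2\leq k\leq n$ in the complex case, and let Assumption~\ref{ass} hold. If an admissible solution $u$ of \eqref{eq:hess} belongs to $W^{2,p}_{\rm loc}(\Omega)$ with $p$ as in \eqref{def:nu}, then $u\in C^{3,\alpha}_{\rm loc}(\Omega)$ for every $\alpha\in(0,1)$. If in addition $f$ is smooth, so is $u$.
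\end{theorem}

\begin{remark}
The exponent $p$ cannot be lowered for any $k$ and $n$. In the real case, let $x'=(x_1,\dots,x_{k-1})$ and $\beta=2-\frac2k$, and view Pogorelov's function $u=(1+x_k^2)|x'|^\beta$ as a function on $\R^n$. Near the origin it is convex and solves \eqref{eq:hess} with the positive analytic right-hand side
$$f=2\beta^{k-1}(1+x_k^2)^{k-2}\big(\beta-1-(\beta+1)x_k^2\big).$$
In the complex case, B\l ocki's function $u=(1+|z_k|^2)|z'|^\beta$ is plurisubharmonic and solves \eqref{eq:hess} with $f=(\frac\beta2)^k(1+|z_k|^2)^{k-2}$. In both cases $|D^2u|$ blows up like the distance to a subspace of codimension $\nu$, raised to the power $-\frac2k$. Hence $u\in W^{2,s}_{\rm loc}$ for all $s<p$, while $u\notin C^2$.
\end{remark}

\begin{remark}
In Theorem~\ref{T:1} we have $p\geq k$. Mollification then shows that $S_k(D^2u)\,dx$ is the Hessian measure of $u$. The theorem therefore covers all continuous weak solutions in the sense of \cite{T97,B05} that belong to $W^{2,p}_{\rm loc}(\Omega)$.
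\end{remark}

In the remaining real case $k=2$ we have $p=1$, and a local $L^1$-bound on $\Delta u$ is automatic. Accordingly, the method gives an estimate without any integrability assumption.

\begin{theorem}\label{T:2}
Consider the real case with $k=2$ and $\Omega=B_2$, and let Assumption~\ref{ass} hold. Every bounded admissible solution $u\in C^\infty(B_2)$ of \eqref{eq:hess} satisfies
$$|D^2u(0)|\leq c\big(n,m,\|f\|_{C^{1,1}(B_2)},\|u\|_{L^\infty(B_2)}\big).$$
\end{theorem}

For constant $f$, this estimate is due to Heinz \cite{H59} for $n=2$, to Warren and Yuan \cite{WY09} for $n=3$, and to Shankar and Yuan \cite{SY25} for $n=4$. Mooney \cite{M25} obtained a bound in terms of the $W^{2,s}$-norm, $s>2$, in all dimensions. The quadratic equation is under very active study, and we claim no priority for Theorem~\ref{T:2}. We include it because it follows quickly from the same lemmas and completes the range of $k$.

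\smallskip

Our approach originates in the work of Bella and Sch\"affner \cite{BS20} on functionals with $(p,q)$-growth, see also \cite{BS21}. Let us explain the connection for $f\equiv1$ and $u\in W^{2,s}$. By concavity, $\Delta u$ is formally a subsolution of the linearized equation,
$$\nabla\cdot(T\nabla\Delta u)\geq0,\qquad T:=DS_k(D^2u),$$
and the coefficients satisfy
$$|T|\lesssim(\Delta u)^{k-1}\in L^{\frac s{k-1}},\qquad |T^{-1}|\lesssim\Delta u\in L^s.$$
An iteration based on the Sobolev inequality in dimension $\ell$ bounds $\Delta u$ provided
\begin{equation}\label{eq:heur}
\frac{k-1}s+\frac1s<\frac2\ell.
\end{equation}
With standard cut-off functions one has $\ell=N$, as in \cite{T71}. The idea of \cite{BS20,BS21} is to obtain the cut-off function from an auxiliary problem that depends on the solution, and in this way to lower the dimension in the embedding. Their optimal radial cut-off gives $\ell=N-1$. In the real case, these two values of $\ell$ turn \eqref{eq:heur} into the two conditions in (A), which Urbas had found earlier. For general linear equations nothing more is true, and the borderline case fails as well, see \cite{AAKT}.

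Theorem~\ref{T:1} corresponds to $\ell=\nu$, with equality in \eqref{eq:heur}. So we have to gain $d$ dimensions instead of one. The additional structure which permits this is that $T$ degenerates, relative to its trace, in at most $\nu$ directions \cite{LT94}. A set of small one-dimensional Hausdorff content misses most spheres, and a radial cut-off can avoid it. A set $E$ of small $d$-dimensional content can in general not be avoided. We show that there is nevertheless a cut-off function which is a \emph{supersolution on $E$}. It is not radial and is obtained by solving a Hessian quotient equation. This is Lemma~\ref{L:cutoff}, which takes the place of \cite[Lemma~3]{BS20}. Used in a comparison argument, it shows that local averages of $\Delta u$ obey the same bounds as averages of a function of $\nu$ variables. This yields a Sobolev inequality of dimension $\nu$ for the level sets of $\Delta u$, and a De Giorgi iteration closes at the critical exponent.

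\smallskip

Section~\ref{sec:prelim} collects the algebraic facts that we need, constructs the cut-off function and derives from it a local maximum principle. Section~\ref{sec:T1} contains a quantitative form of Theorem~\ref{T:1} and the resulting a priori estimate, Corollary~\ref{C:1}. The quadratic equation is treated in Section~\ref{sec:T2}.

\section{Preliminary lemmas}\label{sec:prelim}

For symmetric matrices we write $X:Y=\tr(XY)$, and $T(X):=DS_k(X)$ denotes the gradient of $S_k$ with respect to this scalar product. Balls are open, and the Hausdorff content of $E\subset\R^N$ is
$$\Hc^d(E):=\inf\Big\{\sum_ir_i^d\,:\,E\subset\bigcup_iB_{r_i}(x_i)\Big\}.$$
We begin with known properties of $S_k$.

\begin{lemma}\label{L:alg}
The cone $\Gamma$ is convex and $S_k^{1/k}$ is concave on it. There is $\theta=\theta(n,k)\in(0,1)$ such that for all $X,Y\in\Gamma$
\begin{align}
&T(X):Y\geq kS_k(X)^{1-\frac1k}S_k(Y)^{\frac1k},\quad\mbox{with equality if $Y=X$},\label{eq:garding}\\
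&T(X)\geq\theta\,\frac{S_k(X)}{\tr X}\,I\qquad\mbox{and}\qquad\tr T(X)\leq\theta^{-1}(\tr X)^{k-1},\label{eq:ell}\\
&\mbox{at least $d$ eigenvalues of $T(X)$ are larger than or equal to $\theta\tr T(X)$.}\label{eq:rank}
\end{align}
Moreover, $\nabla\cdot T(D^2u)=0$ in the sense of distributions for every $u\in W^{2,k}_{\rm loc}$.
\end{lemma}

\begin{proof}
Convexity and concavity go back to G\aa rding, see \cite{CNS,B05}. Together with homogeneity they give \eqref{eq:garding}. Let $\lambda_1\geq\dots\geq\lambda_n$ be the entries of $\lambda=\lambda(X)$ and set $t_i:=\partial_i\sigma_k(\lambda)$. In the real case, $\tr X=\sigma_1(\lambda)$ and the eigenvalues of $T(X)$ are the $t_i$. In the complex case, $\tr X=4\sigma_1(\lambda)$ and the eigenvalues are the $\frac14t_i$, each counted twice. Since $\sigma_1^2=|\lambda|^2+2\sigma_2$, we have $|\lambda|\leq\sigma_1(\lambda)$. Now \eqref{eq:ell} and \eqref{eq:rank} follow from the inequalities
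$$0<t_1\leq\dots\leq t_n,\qquad\lambda_1t_1\geq c\,\sigma_k(\lambda),\qquad t_k\geq c\sum_{i=1}^nt_i,$$
which hold with $c=c(n,k)>0$, see \cite{LT94,CW01} and \cite[Section~2]{W09}. The identity $\nabla\cdot T(D^2u)=0$ is classical for smooth $u$ in both settings. It extends to $W^{2,k}_{\rm loc}$ by mollification, because $T$ is a polynomial of degree $k-1$.
\end{proof}

Our subsolutions need not belong to $W^{2,N}$. We therefore derive the maximum principle from the divergence structure.

\begin{lemma}\label{L:ibp}
Let $B$ be a ball, let $u\in W^{2,k}_{\rm loc}(B)$ satisfy $D^2u\in\Gamma$ a.e., and set $T:=T(D^2u)$. Let $z\in C(B)\cap W^{2,k}_{\rm loc}(B)$.
\begin{itemize}
\item[(i)] For every convex $\Phi\in C^2(\R)$ and every non-negative $\zeta\in C_c^\infty(B)$,
\begin{equation}\label{eq:ibp}
\int_B\zeta\,\Phi''(z)\,T\nabla z\cdot\nabla z+\int_B\zeta\,\Phi'(z)\,T:D^2z\leq\int_B\Phi(z)\,T:D^2\zeta.
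\end{equation}
\item[(ii)] If $\{z>0\}\Subset B$ and $T:D^2z\geq0$ a.e.\ in $\{z>0\}$, then $z\leq0$ in $B$.
\end{itemize}
\end{lemma}

\begin{proof}
For smooth $z$, testing $\nabla\cdot T=0$ with $\zeta\nabla\Phi(z)-\Phi(z)\nabla\zeta$ gives \eqref{eq:ibp} with equality. In general we mollify $z$. The mollifications converge locally uniformly and in $W^{2,k}_{\rm loc}$, and $T\in L^{k/(k-1)}_{\rm loc}$. Hence the second and third integrals converge, and Fatou's lemma applies to the first.

For (ii), take $\Phi(t)=t_+^3$ and $\zeta=1$ near the closure of $\{z>0\}$. The right-hand side of \eqref{eq:ibp} vanishes. Since $T$ is positive definite a.e., we get $\nabla z_+=0$ and thus $z_+=0$.
\end{proof}

We come to the central construction. It modifies the standard profile $|x|^2$ by a uniformly small amount, so that it becomes a supersolution on a prescribed small set. The analogous construction with $\nu=0$, where the auxiliary equation is the Monge--Amp\`ere equation and content is volume, is the classical one behind the estimates of Aleksandrov and Krylov.

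\begin{lemma}\label{L:cutoff}
There is $c=c(n,k)$ with the following property. If $E\subset\overline B_1$ is compact and $\Hc^d(E)<\delta$, then there exists $\eta\in C^2(\overline B_1)$ such that
\begin{equation}\label{eq:cutoff}
|x|^2\leq\eta\leq|x|^2+c\,\delta^{\frac1d}\quad\mbox{in $\overline B_1$},\qquad T(X):D^2\eta\leq0\quad\mbox{on $E$ for all $X\in\Gamma$}.
\end{equation}
\end{lemma}

\begin{proof}
Cover $E$ by finitely many balls $B_{r_i}(x_i)$ with $\sum_ir_i^d<\delta$, and let $U$ be their union. Choose $g\in C^\infty(\R^N)$ with $\delta\leq g\leq\delta+\mathbf 1_U$ and $g\geq1$ on $E$. In this proof, $e_\nu(X)$ denotes the $\nu$-th elementary symmetric polynomial of the $N$ real eigenvalues of $X$, also in the complex case. Note that $1\leq\nu<N$.

By a theorem of Trudinger \cite{T95}, the Dirichlet problem for a Hessian quotient equation on a ball, with smooth positive right-hand side and smooth boundary values, has a classical admissible solution. Thus there is $\varphi\in C^2(\overline B_2)$ with $D^2\varphi>0$ and
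\begin{equation}\label{eq:aux}
\frac{\det D^2\varphi}{e_\nu(D^2\varphi)}=g\quad\mbox{in $B_2$},\qquad\varphi=0\quad\mbox{on $\partial B_2$}.
\end{equation}
We show that $\eta:=|x|^2-\frac2\theta\varphi$ satisfies \eqref{eq:cutoff}.

Let $\mu_1\geq\dots\geq\mu_N>0$ be the eigenvalues of $D^2\varphi$ at a point of $E$. Since $e_\nu(D^2\varphi)\geq\mu_1\cdots\mu_\nu$, equation \eqref{eq:aux} gives $\mu_{\nu+1}^d\geq\mu_{\nu+1}\cdots\mu_N\geq1$. Hence $D^2\varphi$ dominates the orthogonal projection onto a subspace of dimension $\nu+1$. By \eqref{eq:rank}, $T(X)$ dominates $\theta\tr T(X)$ times the projection onto a subspace of dimension $d$. As $d+\nu+1>N$, the two subspaces share a unit vector $\xi$, and therefore
$$T(X):D^2\varphi\geq\theta\tr T(X)\,(\xi\otimes\xi):(\xi\otimes\xi)=\theta\tr T(X).$$
This is the second assertion in \eqref{eq:cutoff}.

By convexity $\varphi\leq0$, so it remains to bound $L:=\frac14\max|\varphi|>0$. Set $Z:=\{x\in B_2:|\nabla\varphi(x)|<L\}$. If $|\xi|<L$, the function $\varphi(x)-\xi\cdot x$ attains its minimum in the interior of $B_2$. Thus $\nabla\varphi(Z)=B_L$. Next, let $B_r(y)$ be any ball. The map $x\mapsto x+\frac rL\nabla\varphi(x)$ is injective and sends $Z\cap B_r(y)$ into $B_{2r}(y)$. Its Jacobian is at least $(\frac rL)^\nu e_\nu(D^2\varphi)$, and so
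$$\int_{Z\cap B_r(y)}e_\nu(D^2\varphi)\leq2^N|B_1|L^\nu r^d.$$
We apply this to $B_2$ and to the balls $B_{r_i}(x_i)$ and find
$$|B_1|L^N=\int_Z\det D^2\varphi\leq\int_Z(\delta+\mathbf 1_U)\,e_\nu(D^2\varphi)\leq2^N|B_1|L^\nu(2^d+1)\delta.$$
Hence $L^d\leq2^N(2^d+1)\delta$, as required.
\end{proof}

Inserting this cut-off function into the usual point selection argument of Krylov--Safonov theory (see e.g.\ \cite[Chapter~4]{CC95}), we obtain a local maximum principle in which $\Hc^d$ replaces Lebesgue measure. The constant does not depend on the ellipticity ratio of $T$.

\begin{lemma}\label{L:lmp}
Let $B$, $T$ and $z$ be as in Lemma~\ref{L:ibp}, and suppose $T:D^2z\geq0$ a.e.\ in $B$. For every $q>0$ there is $c=c(n,k,q)$ such that for all $B_R(x_0)\Subset B$
\begin{equation}\label{eq:lmp}
z_+(x_0)^q\leq cR^{-d}\sup_{t>0}\,t^q\,\Hc^d\big(\{z\geq t\}\cap\overline B_R(x_0)\big).
\end{equation}
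\end{lemma}

\begin{proof}
We may assume $x_0=0$, $R=1$ and $z(0)>0$. Denote the supremum in \eqref{eq:lmp} by $Q$. Let $y\in B_1$ be a maximum point of $(1-|x|)^{d/q}z(x)$ on $\overline B_1$, and set
$$t:=z(y),\qquad\rho:=\tfrac12(1-|y|),\qquad E:=\{z\geq\tfrac t2\}\cap\overline B_\rho(y).$$
By the choice of $y$, we have $z(0)^q\leq(2\rho)^dt^q$ and $z\leq2^{d/q}t$ on $\overline B_\rho(y)$.

Let $\delta>\rho^{-d}\Hc^d(E)$. After rescaling, Lemma~\ref{L:cutoff} provides a non-negative $\eta\in C^2(\overline B_\rho(y))$ with $\eta\geq1$ on $\partial B_\rho(y)$, $\eta(y)\leq c\delta^{1/d}$, and $T:D^2\eta\leq0$ a.e.\ on $E$. The function
$$\tilde z:=z-\tfrac t2-2^{d/q}t\,\eta$$
is negative on $\partial B_\rho(y)$. Moreover, $\{\tilde z>0\}\subset E$, so that $T:D^2\tilde z\geq0$ a.e.\ in $\{\tilde z>0\}$. Lemma~\ref{L:ibp}(ii) gives $\tilde z(y)\leq0$, whence $\frac12\leq2^{d/q}c\,\delta^{1/d}$. Letting $\delta\downarrow\rho^{-d}\Hc^d(E)$, we arrive at
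$$\rho^d\leq c'\,\Hc^d(E)\leq c'\,2^qt^{-q}Q$$
with $c'=c'(n,k,q)$. Together with $z(0)^q\leq(2\rho)^dt^q$, this proves \eqref{eq:lmp}.
\end{proof}

\section{Proof of Theorem~\ref{T:1}}\label{sec:T1}

We deduce Theorem~\ref{T:1} from a quantitative statement.

\begin{theorem}\label{T:1b}
Let $k$ and $n$ be as in Theorem~\ref{T:1}, let Assumption~\ref{ass} hold with $\Omega=B_1$, and set $A:=\|\Delta(f^{1/k})\|_{L^\infty(B_1)}$. There is $\e_0=\e_0(n,k,m)>0$ such that for every admissible solution $u\in W^{2,p}(B_1)$ of \eqref{eq:hess} and every $K\geq1+A$,
\begin{equation}\label{eq:epsreg}
\int_{B_1\cap\{\Delta u>K\}}(\Delta u)^p\leq\e_0\qquad\Longrightarrow\qquad\|\Delta u\|_{L^\infty(B_{1/2})}\leq4K.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:1}]
For $B_R(x_0)\Subset\Omega$, we apply Theorem~\ref{T:1b} to $R^{-2}u(x_0+R\,\cdot)$. The smallness condition in \eqref{eq:epsreg} holds for large $K$ by dominated convergence. Thus $\Delta u\in L^\infty_{\rm loc}(\Omega)$, and $u\in W^{2,s}_{\rm loc}(\Omega)$ for all $s<\infty$.

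The rest is standard. On $\Omega'\Subset\Omega$, the Hessian $D^2u$ takes values in $\mathcal K:=\{X\in\Gamma:\tr X\leq M,\ S_k(X)\geq m\}$ for some $M$. By Lemma~\ref{L:alg}, the operator
$$F(Y):=\inf_{X\in\mathcal K}\tfrac1kS_k(X)^{\frac1k-1}\,T(X):Y$$
is concave, uniformly elliptic, and equal to $S_k^{1/k}$ on $\mathcal K$. So $u$ is a $W^{2,N}$-solution, and hence a viscosity solution, of $F(D^2u)=f^{1/k}$ in $\Omega'$. The theorems of Evans--Krylov and Caffarelli \cite[Chapters~6 and~8]{CC95} give $u\in C^{2,\alpha}_{\rm loc}(\Omega')$ for some $\alpha>0$. Schauder theory applied to \eqref{eq:hess} yields the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1b}]
Constants hidden in $\lesssim$ depend on $n$, $k$ and $m$ only. The restrictions on $k$ mean that $\nu\geq2$. Hence $p\geq k$, with equality exactly if $\nu=2$. We set
$$q:=\tfrac34\nu,\qquad T:=T(D^2u),\qquad h:=\Delta u+A|x|^2.$$
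Then $1<q<p$ and $h>0$, and \eqref{eq:ell} gives
\begin{equation}\label{eq:ellh}
h^{-1}|\xi|^2\lesssim T\xi\cdot\xi\quad\mbox{for all $\xi\in\R^N$},\qquad\tr T\lesssim h^{k-1}.
\end{equation}

\step 1 A family of subsolutions.

For $r\in(0,1)$, define
$$P_rg(x):=\int_0^1\omega(s)\fint_{B_{sr}(x)}g\,dy\,ds,\qquad\omega(s):=\tfrac{2(N+2)}N\,s(1-s^N).$$
Since $\int_0^1\omega=1$, the operator $P_r$ is the convolution with a radial probability density supported in $\overline B_r$. We claim that
\begin{equation}\label{eq:sub}
P_rh\in C(B_{1-r})\cap W^{2,k}_{\rm loc}(B_{1-r})\qquad\mbox{and}\qquad T:D^2P_rh\geq0\quad\mbox{a.e.\ in $B_{1-r}$}.
\end{equation}
This regularization of the Laplacian goes back to Bedford and Taylor \cite{BT76} and is also used in \cite{BD11,DK14}.

The derivative of $s\mapsto\fint_{\partial B_s(x)}u$ equals $\frac sN\fint_{B_s(x)}\Delta u$. Integrating this identity and using the continuity of $u$, we find for every $x\in B_{1-r}$
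\begin{equation}\label{eq:mean}
P_r\Delta u(x)=\frac{2(N+2)}{r^2}\fint_{B_r(x)}\big(u(y)-u(x)\big)\,dy.
\end{equation}
The same formula holds for $\psi:=f^{1/k}$ in place of $u$. Since $P_r(|\cdot|^2)-|\cdot|^2$ is constant, \eqref{eq:mean} gives the regularity claimed in \eqref{eq:sub}. We now use \eqref{eq:garding} with $X=D^2u(x)$, once for $Y=D^2u(y)$ and once for $Y=2I$, noting that $S_k(2I)\geq1$. For a.e.\ $x\in B_{1-r}$ this yields
\begin{align*}
T(x):D^2P_rh(x)&\geq k\psi(x)^{k-1}\Big(\frac{2(N+2)}{r^2}\fint_{B_r(x)}\big(\psi(y)-\psi(x)\big)\,dy+A\Big)\\
&=k\psi(x)^{k-1}\big(P_r\Delta\psi(x)+A\big)\geq0.
\end{align*}

\step 2 Reduction of the dimension.

We show that there is $c_0=c_0(n,k)$ such that for $B_{2R}(y)\Subset B_1$, $0<r\leq R$ and $t\geq0$
\begin{equation}\label{eq:morrey}
\big(P_rh(y)-t\big)_+^q\leq c_0\,R^{-d}\,r^{-\nu}\int_{B_{2R}(y)}(h-t)_+^q.
\end{equation}
The point is the factor $r^{-\nu}$. For the average of an arbitrary function over a ball of radius $r$, one would have $r^{-N}$.

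Set $g:=(h-t)_+\mathbf 1_{B_{2R}(y)}$ and $\mathcal M(x):=\sup_{0<s\leq R}s^{-d}\int_{B_s(x)}g^q$. By Vitali's covering lemma,
\begin{equation}\label{eq:vitali}
\Hc^d(\{\mathcal M>a\})\leq5^da^{-1}\int g^q\qquad\mbox{for all $a>0$}.
\end{equation}
For $x\in\overline B_R(y)$, Jensen's inequality, $\omega(s)\lesssim s$ and $\frac\nu q=\frac43<2$ give
$$P_rh(x)-t\leq P_rg(x)\lesssim\int_0^1s\,(sr)^{-\frac\nu q}\mathcal M(x)^{\frac1q}\,ds\lesssim\big(r^{-\nu}\mathcal M(x)\big)^{\frac1q}.$$
In view of \eqref{eq:vitali}, the function $z:=P_rh-t$ thus satisfies
$$\sup_{a>0}\,a^q\,\Hc^d\big(\{z\geq a\}\cap\overline B_R(y)\big)\lesssim r^{-\nu}\int g^q.$$
By \eqref{eq:sub}, Lemma~\ref{L:lmp} applies to $z$, and \eqref{eq:morrey} follows.

\step 3 Improvement between two levels.

For $s\in[1,p]$, $t>0$ and $\rho\in(0,1]$, let
$$Y_s(t,\rho):=\int_{B_\rho\cap\{h>t\}}h^s.$$
We claim that for all $t_0\geq1$, $\tau\in(0,1]$ and $\frac12\leq\rho<\rho'\leq1$
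\begin{equation}\label{eq:onestep}
Y_p\big((1+\tau)t_0,\rho\big)\lesssim\tau^{-\frac92}(\rho'-\rho)^{-\frac{2N}\nu}\,Y_p(t_0,\rho')^{1+\frac2\nu}.
\end{equation}
Set $R:=\frac14(\rho'-\rho)$. In the first two substeps we fix $t\geq1$ and put $\kappa:=\frac13\tau t$. We choose a smooth function $\chi:\R\to[0,1]$ with
$$\chi=0\ \mbox{ on $(-\infty,t+2\kappa]$},\qquad\chi=1\ \mbox{ on $[t+3\kappa,\infty)$},\qquad0\leq\chi'\leq\tfrac2\kappa,$$
and set $v:=\chi(h)$.

\substep{3.1} Caccioppoli inequality. We show that $v\in W^{1,2}(B_{\rho+R})$ and
\begin{equation}\label{eq:cacc}
\int_{B_{\rho+R}}|\nabla v|^2\lesssim\tau^{-1}R^{-2}\,Y_k(t,\rho').
\end{equation}
Let $\Phi$ vanish on $(-\infty,t]$ and satisfy $\Phi''=(\chi')^2$. Then $0\leq\Phi'\leq\frac2\kappa$ and $0\leq\Phi(a)\leq\frac2\kappa(a-t)_+$. Let $\zeta\in C_c^\infty(B_{\rho+2R})$ be non-negative with $\zeta=1$ on $B_{\rho+R}$ and $|D^2\zeta|\lesssim R^{-2}$. For $\e\in(0,R)$, set $v_\e:=\chi(P_\e h)$. From \eqref{eq:ibp} with $z=P_\e h$, \eqref{eq:sub} and \eqref{eq:ellh}, we obtain
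$$\int_{B_{\rho+R}}\frac{|\nabla v_\e|^2}h\lesssim\frac1{\kappa R^2}\int_{B_{\rho+2R}}(P_\e h-t)_+\,h^{k-1}.$$
As $\e\to0$, we have $P_\e h\to h$ in $L^k(B_{\rho+2R})$. Hence the last integral has a limit, which is at most $Y_k(t,\rho')$. Along a subsequence, $h^{-1/2}\nabla v_\e$ therefore converges weakly in $L^2(B_{\rho+R})$. Since $h^{1/2}\in L^2$, the gradients $\nabla v_\e$ then converge weakly in $L^1$. Together with $v_\e\to v$ in $L^1$, this shows $v\in W^{1,1}(B_{\rho+R})$ and
$$\int_{B_{\rho+R}}\frac{|\nabla v|^2}h\lesssim\frac1{\kappa R^2}\,Y_k(t,\rho').$$
Finally, $\nabla v=0$ a.e.\ on $\{v=1\}\supset\{h\geq2t\}$, and \eqref{eq:cacc} follows.

\substep{3.2} Sobolev inequality in dimension $\nu$. We show that
\begin{equation}\label{eq:level}
|B_\rho\cap\{h>(1+\tau)t\}|\lesssim\tau^{-\frac92}R^{-\frac{2N}\nu}\big(t^{-q}Y_q(t,\rho')\big)^{\frac2\nu}\,Y_k(t,\rho').
\end{equation}
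We may assume $Y_q(t,\rho')>0$ and define $r>0$ by
$$r^\nu:=c_0\,\kappa^{-q}R^{-d}\,Y_q(t,\rho').$$
Since $\frac{2q}\nu=\frac32$ and $2+\frac{2d}\nu=\frac{2N}\nu$, estimate \eqref{eq:level} amounts to
\begin{equation}\label{eq:level2}
|B_\rho\cap\{h>(1+\tau)t\}|\lesssim\tau^{-3}\,\frac{r^2}{R^2}\,Y_k(t,\rho').
\end{equation}
If $r>R$, this is immediate from $t\geq1$. If $r\leq R$, then \eqref{eq:morrey} gives $P_rh\leq t+\kappa$ in $B_\rho$. Because $v\leq\frac h{t+2\kappa}$, we infer
$$P_rv\leq\frac{t+\kappa}{t+2\kappa}\leq1-\frac\tau5\qquad\mbox{in $B_\rho$}.$$
On the other hand, $v=1$ on $\{h>(1+\tau)t\}$. As $P_r$ is an average of translations by vectors of length at most $r$, we conclude that
$$\frac{\tau^2}{25}\,|B_\rho\cap\{h>(1+\tau)t\}|\leq\int_{B_\rho}|v-P_rv|^2\leq r^2\int_{B_{\rho+R}}|\nabla v|^2.$$
Now \eqref{eq:level2} follows from \eqref{eq:cacc}.

\substep{3.3} Proof of \eqref{eq:onestep}. We sum over dyadic levels, as in Maz'ya's truncation method. For $i\geq0$, set $t_i:=2^it_0$ and $b_{s,i}:=t_i^{p-s}Y_s(t_i,\rho')$. Then
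\begin{equation}\label{eq:b}
\sup_ib_{s,i}\leq Y_p(t_0,\rho')\quad\mbox{if $s\leq p$},\qquad\sum_{i}b_{s,i}\leq\frac{Y_p(t_0,\rho')}{1-2^{s-p}}\quad\mbox{if $s<p$}.
\end{equation}
The second bound follows by summing the geometric series $\sum_{t_i<h}t_i^{p-s}$ under the integral. Using \eqref{eq:level} with $t=t_i$ and the identity $\frac{2p}\nu=k$, we get
$$Y_p\big((1+\tau)t_0,\rho\big)\leq\sum_i(4t_i)^p\,|B_\rho\cap\{h>(1+\tau)t_i\}|\lesssim\tau^{-\frac92}R^{-\frac{2N}\nu}\sum_ib_{q,i}^{2/\nu}\,b_{k,i}.$$
If $\nu>2$, then $k<p$, and we bound the last sum by $(\sup_ib_{q,i})^{2/\nu}\sum_ib_{k,i}$. If $\nu=2$, we bound it by $(\sup_ib_{k,i})\sum_ib_{q,i}$ and recall that $q<p$. In both cases, \eqref{eq:b} yields \eqref{eq:onestep}.

\step 4 Iteration and conclusion.

For $j\geq0$, set
$$K_j:=(2-2^{-j})\,2K,\qquad\rho_j:=\tfrac12+2^{-j-1},\qquad y_j:=Y_p(K_j,\rho_j).$$
Then $K_{j+1}=(1+\tau_j)K_j$ with $2^{-j-2}\leq\tau_j\leq1$. By \eqref{eq:onestep},
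$$y_{j+1}\leq c_1\Lambda^jy_j^{1+\frac2\nu},\qquad\mbox{where $c_1=c_1(n,k,m)$ and $\Lambda:=2^{\frac92+\frac{2N}\nu}$}.$$
If $y_0\leq\e_1:=c_1^{-\nu/2}\Lambda^{-\nu^2/4}$, induction gives $y_j\leq\Lambda^{-j\nu/2}y_0\to0$. In that case $0<\Delta u\leq h\leq4K$ a.e.\ in $B_{1/2}$.

Since $A\leq K$, on the set $\{h>2K\}$ we have $\Delta u>K$ and $h\leq2\Delta u$. Therefore
$$y_0\leq2^p\int_{B_1\cap\{\Delta u>K\}}(\Delta u)^p,$$
and \eqref{eq:epsreg} holds with $\e_0:=2^{-p}\e_1$.
\end{proof}

Above the critical exponent, Theorem~\ref{T:1b} turns into a polynomial a priori bound.

\begin{corollary}\label{C:1}
In the setting of Theorem~\ref{T:1b}, for every $s>p$ there is $c=c(n,k,m,s)$ such that
$$\|\Delta u\|_{L^\infty(B_{1/2})}\leq c\Big(1+A+\|\Delta u\|_{L^s(B_1)}^{\frac s{s-p}}\Big).$$
\end{corollary}

\begin{proof}
The integral in \eqref{eq:epsreg} is at most $K^{p-s}\|\Delta u\|_{L^s(B_1)}^s$. We may therefore take
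\[K=1+A+\big(\e_0^{-1}\|\Delta u\|^s_{L^s(B_1)}\big)^{\frac1{s-p}}.\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{T:2}}\label{sec:T2}

Here $N=n$, $k=2$ and $d=n-1$. As in \cite{MSY19,M21}, we reduce the estimate to the construction of a barrier for the Pogorelov-type estimate of Chou and Wang. The barrier is supplied by Lemma~\ref{L:lmp}. We use four known results, in which a smooth function is called admissible if its Hessian lies in $\Gamma$.
\begin{itemize}
\item[(a)] On a ball, the Dirichlet problem for \eqref{eq:hess} with a positive constant right-hand side and smooth boundary values has an admissible solution that is smooth up to the boundary \cite{CNS}.
\item[(b)] For a smooth admissible solution of \eqref{eq:hess} in $B_r(x)$, the quantity $|\nabla u(x)|$ is bounded in terms of $n$, $r$, $\sup|u|$ and $\|f^{1/2}\|_{C^{0,1}}$ \cite{T97,CW01}.
\item[(c)] Let $U$ be a bounded domain and let $u,\bar u\in C^\infty(\overline U)$ be admissible. Suppose that $u$ solves \eqref{eq:hess}, that $\bar u>u$ in $U$, and that $\bar u=u$ on $\partial U$. Then $\sup_U(\bar u-u)^4|D^2u|$ is bounded in terms of $n$, $m$, $\|f\|_{C^{1,1}}$, the diameter of $U$ and the $C^1(\overline U)$-norms of $u$ and $\bar u$ \cite{CW01}, see also \cite[Section~4]{W09}.
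\item[(d)] For $g\in C_c^\infty(\R^n)$ and $t>0$, one has $t\,\Hc^{n-1}(\{g\geq t\})\leq c(n)\|\nabla g\|_{L^1}$. This is the boxing inequality \cite{G60} combined with the coarea formula.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T:2}]
All constants may now depend on the quantities listed in the theorem. By (a), there is an admissible $v\in C^\infty(\overline B_1)$ with $S_2(D^2v)=\frac m2$ in $B_1$ and $v=u$ on $\partial B_1$. Set
$$w:=v-u,\qquad X:=\tfrac12D^2(u+v)\in\Gamma,\qquad T:=T(X),\qquad b:=\tr X.$$
Since $S_2$ is a quadratic form,
\begin{equation}\label{eq:w}
T:D^2w=S_2(D^2v)-S_2(D^2u)\leq-\tfrac m2.
\end{equation}
In particular, $w$ has no interior minimum, and so $w>0$ in $B_1$. Moreover, $v$ is subharmonic and thus lies below the harmonic function $H$ with boundary values $u$. Hence $|v|\leq\|u\|_{L^\infty}$, and integration by parts gives $\int_{B_{7/8}}b\lesssim1$. By concavity $S_2(X)\geq\frac m2$, so that \eqref{eq:ell} yields
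\begin{equation}\label{eq:ellb}
b^{-1}|\xi|^2\lesssim T\xi\cdot\xi\lesssim b\,|\xi|^2.
\end{equation}

Consider $z:=\log\frac Mw\geq0$, where $M:=2\|u\|_{L^\infty}+1$. By \eqref{eq:w},
$$T:D^2z\geq T\nabla z\cdot\nabla z+\frac m{2w}\geq0.$$
We multiply this by $\zeta^2$, where $\zeta\in C_c^\infty(B_{7/8})$ equals one on $B_{3/4}$. Using $\nabla\cdot T=0$ and Young's inequality, we obtain
$$\int\zeta^2\Big(T\nabla z\cdot\nabla z+\frac mw\Big)\leq4\int T\nabla\zeta\cdot\nabla\zeta\lesssim1.$$
Since $z\leq\frac Mw$ and $|\nabla z|\leq b^{-1}|\nabla z|^2+b$, this and \eqref{eq:ellb} give $\|z\|_{W^{1,1}(B_{3/4})}\lesssim1$. Applying (d) to the product of $z$ with a cut-off function, we get
$$\sup_{t>0}\,t\,\Hc^{n-1}\big(\{z\geq t\}\cap\overline B_{1/2}\big)\lesssim1.$$
Lemma~\ref{L:lmp} with $q=1$ now shows $z(0)\lesssim1$. In other words, $w(0)\geq2\gamma$ for some $\gamma>0$ that depends only on the data.

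Let $U$ be the component of $\{w>\gamma\}$ that contains the origin. By (b), $\|\nabla u\|_{L^\infty(B_1)}\lesssim1$. Hence $\|H\|_{C^{1/2}(\overline B_1)}\lesssim1$, and $w\leq H-u\lesssim(1-|x|)^{1/2}$. It follows that ${\rm dist}(U,\partial B_1)\gtrsim1$, and (b) also gives $\|\nabla v\|_{L^\infty(U)}\lesssim1$. Finally, (c) with $\bar u=v-\gamma$ yields $\gamma^4|D^2u(0)|\lesssim1$.
\end{proof}

\end{document}
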